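\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\mathbf k}
\newcommand{\Der}{\mathsf D}
\newcommand{\Dual}{\mathbb D}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\rhom}{\mathrm R\mathcal Hom}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\cat}{\operatorname{cat}}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{example}[teo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\title[Light cones and the Hopf--Rinow theorem]{Light cones and the Hopf--Rinow theorem in semi-Riemannian manifolds}
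\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Hopf--Rinow theorem for geodesically complete semi-Riemannian manifolds of arbitrary signature. Suppose that a spacelike and a timelike submanifold of complementary dimensions meet only at $x$. Then every point through which each of them can be made to pass, by a compactly supported deformation preserving its causal character, lies in the closure of the image of $\exp_x$. No symmetry, and no bound on the derivatives of the metric, is assumed. It follows that the exponential map has dense image for every complete metric whose light cones are pinched between those of product metrics. The same is shown for almost every left-invariant metric on a compact Lie group and for all nearby complete metrics, while a left-invariant metric on $\mathrm{SU}(3)$ is found which is not geodesically connected. The proofs use the microlocal theory of sheaves.
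\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Completeness of a Riemannian metric guarantees that any two points are joined by a geodesic. For indefinite metrics this is false even in constant curvature: the exponential maps of de Sitter and anti-de Sitter spaces miss open sets. The variational proof breaks down for two reasons. The action functional is strongly indefinite, so that there is nothing to minimize; and completeness gives no control on sequences of geodesics of bounded length whose velocities approach the light cone. Javaloyes and Piccione \cite{JP} computed the conjugate points and the Maslov index in locally symmetric manifolds and in Lie groups with a bi-invariant metric, as a first step towards the global geometry of the semi-Riemannian exponential map. In this paper we consider the most basic global question about this map, the size of its image. We ask what completeness implies about it when no explicit computation is possible.

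Causally related points of a globally hyperbolic spacetime are joined by a geodesic \cite{Av,Se}. The results that we know for arbitrary pairs of points recover the missing compactness from an additional hypothesis. This may be the presence of Killing fields \cite{BC,CFS,GPS}, an orthogonal splitting with bounds and asymptotic sign conditions on the derivatives of the metric \cite{AM,BFM}, or a pseudoconvexity assumption on the geodesics themselves \cite{BP}; see the surveys \cite{CS,Sa}. We will show that, if one asks only that the image of the exponential map be \emph{dense}, then completeness together with a condition on the light cones is enough, in every signature. There is a precedent for this form of the statement in Ekeland's Hopf--Rinow theorem for Riemannian Hilbert manifolds \cite{Ek}.

Our main result (Theorem~\ref{thm:main}) is the following. Let $S$ and $T$ be properly embedded submanifolds of complementary dimensions in a complete semi-Riemannian manifold, respectively spacelike and timelike, which meet only at $x$. \emph{If each of them can be deformed so as to pass through $y$, with compact support and without losing its causal character, then $y$ is a limit of endpoints of geodesics issuing from $x$.} In a Riemannian manifold $T$ is a point, $S$ is the whole manifold, and the hypothesis always holds. In de Sitter space it is $T$ that cannot be moved freely, and the theorem gives exactly the closure of the image of $\exp_x$. In anti-de Sitter space it is $S$.

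As a consequence, the exponential map has dense image for every complete metric whose light cones are pinched between those of product metrics (Corollary~\ref{cor:product}). On a closed manifold which is locally a Riemannian product, it suffices that the complete metric be positive on one foliation and negative on the other (Corollary~\ref{cor:closed}). This covers large deformations of every bi-invariant metric on a compact Lie group.

A second result requires no distinguished submanifolds. Consider a line of dual metrics $H+aC$ on a closed manifold $M$, where $C$ is positive definite and Poisson commutes with $H$. We prove that the exponential map at a given point has dense image for all these metrics, and for all complete metrics near them, with at most $\cat(M)$ exceptional values of $a$ (Theorem~\ref{thm:pencil}). Here $\cat$ is the Lusternik--Schnirelmann category. In particular, for almost every left-invariant metric on a compact Lie group, of any signature, each point is joined to an open dense set of points (Corollary~\ref{cor:groups}). Some restriction is necessary: a left-invariant metric on $\mathrm{SU}(3)$ need not be geodesically connected (Proposition~\ref{prop:su3}).

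Both theorems rest on one construction. To a point $x$ we attach a complex of sheaves which depends only on the light cones, and we prove that, for \emph{every} complete metric with these cones, its support lies in the closure of the image of $\exp_x$ (Theorem~\ref{thm:sheaf}). We use the microlocal theory of Kashiwara and Schapira \cite{KS}, brought into symplectic topology by Tamarkin \cite{Ta}, and the quantization theorem of Guillermou, Kashiwara and Schapira \cite{GKS}. The idea that pushing a sheaf indefinitely along positive isotopies yields an object with a universal property is due to Kuo \cite{Ku}, and the formal part of Proposition~\ref{prop:wrap} is a version of his theorem. What we add is that a complete geodesic flow can be used for this purpose, and that doing so controls the support. Positive contact isotopies were used earlier in Lorentzian geometry, for questions of causality, by Chernov and Nemirovski \cite{CN}.

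The facts about sheaves that we need are collected in Section~\ref{sec:prel}. Completeness is exploited in Section~\ref{sec:complete}, and the existence theorems are proved in Section~\ref{sec:existence}. In Section~\ref{sec:final} we test the hypotheses on examples and we treat invariant metrics on compact Lie groups.

\section{Microlocal preliminaries}\label{sec:prel}

\subsection{Estimates for the microsupport}
Manifolds are smooth and without boundary. We use coefficients in $\kk=\Z/2$, so that orientations play no role. By a \emph{sheaf} on a manifold $X$ we mean an object of the unbounded derived category $\Der(X)$ of sheaves of $\kk$-vector spaces. For a locally closed set $Z$, we denote by $\kk_Z$ the constant sheaf on $Z$ extended by zero, and we set $F_Z=F\otimes\kk_Z$ and $\delta_x=\kk_{\{x\}}$. The Verdier dual $\Dual$ satisfies $\Hom(F,\Dual E)\cong\Hom(E,\Dual F)$ and $\Dual\delta_x=\delta_x$.

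The \emph{microsupport} $\MS(F)$ is a closed conic subset of $T^*X$ whose intersection with the zero section is $\supp F$. If $Z$ is a properly embedded submanifold, $\MS(\kk_Z)$ is its conormal bundle. On $\R$, with coordinates $(t,\tau)$ on $T^*\R$, the sheaves $\kk_{(a,\infty)}$ and $\kk_{(a,b]}$ have microsupport in $\{\tau\le0\}$. We say that $F$ \emph{avoids} a conic set if $\MS(F)$ contains no nonzero element of that set. The complement of the zero section is denoted by $\dot T^*X$.

In what follows $Q$ is a convex open subset of some $\R^m$, and $q:X\times Q\to X$ and $\pi:X\times Q\to Q$ are the projections. Covectors on $X\times Q$ are written $(\eta,\zeta)$, with $\eta\in T^*X$ and $\zeta\in T^*Q$. We will use the following results.

\begin{itemize}
\item[(F1)] The functor $q^{-1}$ is fully faithful, and its image consists of the sheaves on whose microsupport $\zeta=0$. In particular, a sheaf avoiding $\dot T^*X$ is locally constant, i.e., it has locally constant cohomology \cite[2.7.8, 5.4.5]{KS}.

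\item[(F2)] In local coordinates, every element of $\MS(\rhom(F,E))$ is a limit of differences $\eta'_j-\eta_j$, with $\eta_j\in\MS(F)$ and $\eta'_j\in\MS(E)$, whose base points converge to its own. Moreover $\MS(\Dual F)\subset-\MS(F)$, and if $F$ avoids $-\MS(E)$ then $\MS(F\otimes E)\subset\MS(F)+\MS(E)$ \cite[5.4.14, 6.4.5]{KS}.

\item[(F3)] If $\pi$ is proper on $\supp F$, then $\MS(\mathrm R\pi_*F)\subset\{\zeta:(0,\zeta)\in\MS(F)\}$ \cite[5.4.4]{KS}.

\item[(F4)] If $Q=\R$, every element of $\MS(\mathrm Rq_!F)$ is the limit of a sequence $\eta_j$ such that $(\eta_j,t_j,\tau_j)\in\MS(F)$ for some $t_j\in\R$ and $\tau_j\to0$. No properness is required \cite[Lemma~3.3]{Ta}, \cite[Theorem~1.16]{GS}.

\item[(F5)] Let $(\Phi_w)_{w\in\R^2}$ be a smooth family of homogeneous symplectic diffeomorphisms of $\dot T^*X$, with $\Phi_{w_0}=\mathrm{id}$, and let $\alpha$ be the Liouville form. For every $A\in\Der(X)$ there is $F\in\Der(X\times\R^2)$, equal to $A$ on $X\times\{w_0\}$, such that every nonzero element of $\MS(F)$ over $w$ has the form
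\[
\big(\Phi_w(\xi),\,-\alpha(\partial_w\Phi_w(\xi))\big),\qquad 0\ne\xi\in\MS(A).
\]
This is the composition of $A$ with the kernel of \cite[Theorem~3.7, Remark~3.9]{GKS}.
\end{itemize}

The estimates are stated in the references for bounded complexes. Boundedness is needed only in the non-characteristic deformation lemma, which is proved for unbounded complexes in \cite{RS}; see also \cite[Section~2]{Ku}.

\subsection{Families of sheaves}

\begin{lem}\label{lem:tail}
If $F\in\Der(X\times\R)$ and $\MS(F)\subset\{\tau\le0\}$, then $\mathrm Rq_!(F_{\{t>a\}})\to\mathrm Rq_!F$ is an isomorphism for every $a\in\R$.
\end{lem}

\begin{proof}
The restriction $F'$ of $F$ to a line $\{z\}\times\R$ has microsupport in $\{\tau\le0\}$ by \cite[6.4.4]{KS}. By (F2), so does the compactly supported sheaf $F'_{(b,a]}$. The microlocal Morse lemma \cite[5.4.19]{KS}, applied to the function $t$, gives $\RG_c((b,a];F')=0$. Letting $b\to-\infty$, we see that all stalks of $\mathrm Rq_!(F_{\{t\le a\}})$ vanish.
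\end{proof}

By a \emph{compact cone} we mean the set of nonnegative multiples of the elements of a compact subset of $\dot T^*X$. Norms of covectors are taken in an auxiliary Riemannian metric.

\begin{lem}\label{lem:invariance}
Let $E\in\Der(X)$ and $F\in\Der(X\times Q)$. Assume that locally over $Q$ there are a compact cone $\Gamma$, avoided by $E$, and a constant $c$ such that
\begin{equation}\label{eq:cone}
(\eta,\zeta)\in\MS(F),\ \zeta\ne0\quad\Longrightarrow\quad\eta\in\Gamma\ \text{ and }\ |\zeta|\le c|\eta|.
\end{equation}
Then, for every nonempty convex open set $Q_0\subset Q$, restriction to $X\times Q_0$ induces an isomorphism on $\RHom(F,q^{-1}E)$ and on $\RHom(q^{-1}E,F)$.
\end{lem}

\begin{proof}
It suffices to show that $\mathrm R\pi_*\rhom(F,q^{-1}E)$ and $\mathrm R\pi_*\rhom(q^{-1}E,F)$ are locally constant. The two proofs are identical, and we give the first. We may assume that \eqref{eq:cone} holds over all of $Q$.

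Let $K$ be a compact neighborhood of the projection of $\Gamma$ to $X$. By (F1), $F_{(X\setminus K)\times Q}$ is pulled back from $X$, and for such a sheaf the assertion is clear. We may thus replace $F$ by $F_{K\times Q}$, which still satisfies \eqref{eq:cone}, and apply (F3).

Suppose that $(0,\zeta)\in\MS(\rhom(F,q^{-1}E))$ with $\zeta\ne0$. By (F2) there are $(\eta_j,\zeta_j)\in\MS(F)$ and $\eta'_j\in\MS(E)$ with $\eta'_j-\eta_j\to0$ and $\zeta_j\to-\zeta$. By \eqref{eq:cone}, $\eta_j\in\Gamma$ for large $j$, and $|\eta_j|$ is bounded away from zero. Hence $\eta_j/|\eta_j|$ and $\eta'_j/|\eta_j|$ have a common limit point. This is a nonzero element of $\Gamma\cap\MS(E)$, a contradiction.
\end{proof}

\section{Completeness and light cones}\label{sec:complete}

Let $M$ be a connected manifold. A continuous function $h:T^*M\to[0,\infty)$ will be called a \emph{complete Hamiltonian} if it is positively homogeneous of degree one, it is smooth on the open cone $U=\{h>0\}$, and its Hamiltonian flow $\varphi^t$ on $U$ is defined for all $t$.

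Such a flow does not in general extend smoothly to $\dot T^*M$. We will cut it off, which creates spurious orbits near the boundary of $U$ and at infinity. Completeness ensures that, as the cutoff is removed, the spurious orbits leave every compact subset of $U$. They then cease to move the sheaf.

\begin{prop}\label{prop:wrap}
Let $h$ be a complete Hamiltonian. For every $A\in\Der(M)$ there is a morphism $A\to L_hA$ with the following properties:
\begin{itemize}
\item[(a)] $L_hA$ avoids $U$, and the nonzero elements of $\MS(L_hA)$ lie in $\MS(A)\cup\overline U$;
\item[(b)] if $E$ avoids $U$, every morphism $A\to E$ extends uniquely to $L_hA$;
\item[(c)] $\supp L_hA$ is contained in the union of $\supp A$ with the closure of the projection to $M$ of $\bigcup_{t\ge0}\varphi^t(\MS(A)\cap U)$.
\end{itemize}
\end{prop}

\begin{proof}
Choose a smooth function $r:U\to[0,\infty)$, invariant under dilations, which is proper on $U/\R_{>0}$. Choose smooth nondecreasing functions $\chi,\nu:\R\to\R$ that vanish on $(-\infty,0]$, with $\chi(t)=1$ and $\nu(t)=t$ for $t\ge1$. The functions
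\[
h_s=\chi(s-r)\,h,
\]
extended by zero, are smooth on $\dot T^*M$, nondecreasing in $s$, and supported in $\{r\le s\}$. Let $\varphi^t_s$ be the flow of $h_s$, and set $\Phi_{s,t}=\varphi_s^{\nu(t)}$. Let $F\in\Der(M\times\R^2)$ be given by (F5), with $w_0=(0,-1)$. The nonzero elements $(\eta,s,\sigma,t,\tau)$ of $\MS(F)$ satisfy, for some nonzero $\xi\in\MS(A)$,
\begin{equation}\label{eq:SSF}
\eta=\Phi_{s,t}(\xi),\qquad
\sigma=-\int_0^{\nu(t)}(\partial_sh_s)\big(\varphi_s^{t'}\xi\big)\,\mathrm dt',\qquad
\tau=-\nu'(t)\,h_s(\eta).
\end{equation}
In particular $\sigma,\tau\le0$, and by (F1) $F=q^{-1}A$ on $\{t<0\}$. We define
\[
L_hA=\mathrm Rq_!F\,[2],
\]
and we let $A\cong\mathrm Rq_!(F_{\{t<0\}})[2]\to L_hA$ be the natural morphism.

\smallskip
\emph{Proof of} (b). The flow $\varphi_s^t$ fixes the complement of $\{r\le s\}$ pointwise. Thus, if $(\sigma,\tau)\ne0$ in \eqref{eq:SSF}, then $r(\eta)\le s$. By compactness and homogeneity, $|(\sigma,\tau)|\le c|\eta|$ for $(s,t)$ in a bounded set. Hence Lemma~\ref{lem:invariance} applies, with cones $\Gamma$ generated by the sets $\{r\le s\}\subset U$. Since $q^!=q^{-1}[2]$, we obtain
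\[
\RHom(L_hA,E)\cong\RHom(F,q^{-1}E)\cong\RHom\big(F|_{\{t<0\}},q^{-1}E|_{\{t<0\}}\big)\cong\RHom(A,E).
\]

\smallskip
\emph{Removal of the cutoff.} Let $q':M\times\R^2\to M\times\R$ forget the variable $s$, and set $F^\infty=\mathrm Rq'_!F[1]$. Then $F^\infty$ is the pullback of $A$ on $\{t<0\}$, and $L_hA=\mathrm Rq_!F^\infty[1]$, where $q$ now denotes the projection $M\times\R\to M$. We claim that every element $(\eta,t,\tau)$ of $\MS(F^\infty)$ satisfies
\begin{equation}\label{eq:claim}
\begin{aligned}
&\tau=-\nu'(t)\,h(\eta),\\
&\eta\in\varphi^{\nu(t)}\big(\MS(A)\cap U\big)&&\text{if }\eta\in U,\\
&\eta\in\MS(A)&&\text{if }0\ne\eta\notin\overline U.
\end{aligned}
\end{equation}

By Lemma~\ref{lem:tail}, $F^\infty\cong\mathrm Rq'_!(F_{\{s>j\}})[1]$ for every $j$. By (F2) and (F4) there are therefore elements $(\eta_j,s_j,\sigma_j,t_j,\tau_j)$ of $\MS(F)$ with $s_j\ge j$ and $(\eta_j,t_j,\tau_j)\to(\eta,t,\tau)$.

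If $\eta\notin U$, then $|\tau_j|\le\nu'(t_j)h(\eta_j)\to0$, so $\tau=0$. If moreover $0\ne\eta\notin\overline U$, then for large $j$ the covector $\eta_j$ is fixed by all the flows. It thus belongs to $\MS(A)$, and so does $\eta$.

If $\eta\in U$, we use completeness. For large $j$ the arcs $\{\varphi^{-t'}(\eta_j):0\le t'\le\nu(t_j)\}$ lie in one compact subset of $U$, and $h_{s_j}=h$ in a neighborhood of that subset. These arcs are then orbits of $h_{s_j}$. By \eqref{eq:SSF}, $\varphi^{-\nu(t_j)}(\eta_j)\in\MS(A)$ and $\tau_j=-\nu'(t_j)h(\eta_j)$. Passing to the limit proves \eqref{eq:claim}.

\smallskip
\emph{Proof of} (c). Let $V$ be the complement of the closed set described in (c). By \eqref{eq:claim}, over $V\times\R$ we have $\eta\notin U$, and hence $\tau=0$, on $\MS(F^\infty)$. So $F^\infty|_{V\times\R}$ is pulled back from $V$. It vanishes for $t<0$, hence everywhere, and $L_hA|_V=0$.

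\smallskip
\emph{Proof of} (a). The second assertion follows from \eqref{eq:claim} and (F4). For the first, Lemma~\ref{lem:tail} gives $L_hA\cong\mathrm Rq_!(F^\infty_{\{t>1\}})[1]$. By \eqref{eq:claim} and (F2), the microsupport of $F^\infty_{\{t>1\}}$ is contained in $\{\tau\le-h(\eta)\}$. By (F4), $h=0$ on $\MS(L_hA)$.
\end{proof}

\begin{rem}\label{rem:riem}
Let $M$ be closed and let $h$ be the norm of a Riemannian metric. Then $L_hA$ is locally constant. In the proof we can take $r=0$, so that each $\Phi_{s,t}$ belongs to the geodesic flow. Suppose that $\MS(A)$ lies in a closed cone $\Gamma$ invariant under this flow. Then Lemma~\ref{lem:invariance} applies with this cone, and the conclusion of (b) holds for every $E$ that avoids $\Gamma$.
\end{rem}

\begin{cor}\label{cor:dual}
Let $h$ be a complete Hamiltonian with $h(-\eta)=h(\eta)$, and let $x\in M$. The sheaf $R_h=\Dual L_h\delta_x$, with its morphism $R_h\to\delta_x$, has the following properties:
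\begin{itemize}
\item[(a)] $R_h$ avoids $U$, and the nonzero elements of $\MS(R_h)$ lie in $T_x^*M\cup\overline U$;
\item[(b)] if $A$ avoids $U$, every morphism $A\to\delta_x$ lifts uniquely to $R_h$;
\item[(c)] $\supp R_h\subset\supp L_h\delta_x$.
\end{itemize}
\end{cor}

\begin{proof}
Parts (a) and (c) follow from (F2). If $A$ avoids $U$ then so does $\Dual A$, and therefore
\[
\Hom(A,R_h)\cong\Hom(L_h\delta_x,\Dual A)\cong\Hom(\delta_x,\Dual A)\cong\Hom(A,\delta_x).\qedhere
\]
\end{proof}

Let now $g$ be a semi-Riemannian metric on $M$, and let $g^*$ be the dual quadratic form on $T^*M$. We denote by $U^+=\{g^*>0\}$ and $U^-=\{g^*<0\}$ the cones of spacelike and of timelike covectors. Throughout the paper $g$ is called \emph{complete} if its non-null geodesics are defined on the whole line; nothing is required of the null ones. We write $\mathcal E_x$ for the set of endpoints of the non-null geodesic segments issuing from $x$.

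\begin{teo}\label{thm:sheaf}
Let $(M,g)$ be complete and let $x\in M$. There are sheaves and morphisms $\delta_x\leftarrow\mathcal R\to\mathcal N$ such that:
\begin{itemize}
\item[(a)] $\mathcal R$ avoids $U^-$, and if $A$ avoids $U^-$, every morphism $A\to\delta_x$ lifts uniquely to $\mathcal R$;
\item[(b)] $\mathcal N$ avoids both $U^+$ and $U^-$, and if $B$ avoids $U^+$, every morphism $\mathcal R\to B$ extends uniquely to $\mathcal N$;
\item[(c)] $\supp\mathcal N\subset\overline{\mathcal E_x}$.
\end{itemize}
\end{teo}

\begin{proof}
The functions $h^\pm=\sqrt{\max(\pm g^*,0)}$ are complete Hamiltonians, since their orbits project to the unit speed spacelike and timelike geodesics. Set $\mathcal R=R_{h^-}$ and $\mathcal N=L_{h^+}\mathcal R$. Part (a) is Corollary~\ref{cor:dual}. Part (b) follows from Proposition~\ref{prop:wrap}, because $\mathcal R$ avoids $U^-$ and $\overline{U^+}\cap U^-=\emptyset$.

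By part (c) of those two results, $\supp\mathcal R\subset\overline{\mathcal E_x}$. By Corollary~\ref{cor:dual}(a), $\MS(\mathcal R)\cap U^+\subset T_x^*M$. A second application of Proposition~\ref{prop:wrap}(c) gives (c).
\end{proof}

Properties (a) and (b) determine $\mathcal N$ up to isomorphism, and they mention only the cones $U^\pm$. Thus $\supp\mathcal N$ is a conformal invariant, and (c) holds for all complete metrics in the conformal class. To find geodesics, it remains to prove that $\mathcal N$ does not vanish.

\section{Existence of geodesics}\label{sec:existence}

\subsection{Spacelike and timelike submanifolds}
A submanifold is \emph{spacelike} (resp., \emph{timelike}) if $g$ is positive (resp., negative) definite on it. A point counts as both.

\begin{defin}\label{def:move}
A properly embedded spacelike (resp., timelike) submanifold $Z\subset M$ \emph{can be moved to} $y\in M$ if there is a smooth family of proper spacelike (resp., timelike) embeddings $\iota_\lambda:Z\to M$, $\lambda\in[0,1]$, independent of $\lambda$ outside a compact subset of $Z$, such that $\iota_0$ is the inclusion and $y\in\iota_1(Z)$.
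\end{defin}

\begin{teo}\label{thm:main}
Let $(M,g)$ be a complete semi-Riemannian manifold. Let $S$ and $T$ be properly embedded submanifolds, respectively spacelike and timelike, with $\dim S+\dim T=\dim M$ and $S\cap T=\{x\}$. If both $S$ and $T$ can be moved to $y$, then $y\in\overline{\mathcal E_x}$.
\end{teo}

\begin{proof}
Let $S_\lambda$ and $T_\lambda$ be the two deformations, reparametrized so that they are defined for $\lambda\in\R$ and constant for $\lambda\le0$ and for $\lambda\ge1$. Set $p=\dim S$. The metric has signature $(p,\dim T)$. Therefore the nonzero conormals of $T_\lambda$ are spacelike, those of $S_\lambda$ are timelike, and $S_\lambda$ is transverse to $T_\lambda$.

Consider the properly embedded submanifolds of $M\times\R$
\[
\mathbb S=\{(z,\lambda):z\in S_\lambda\},\qquad\mathbb T=\{(z,\lambda):z\in T_\lambda\}.
\]
By transversality, the projection $\mathbb S\cap\mathbb T\to\R$ is a local diffeomorphism. It is proper, because the deformations have compact support. It is thus a covering, with one sheet since $S\cap T=\{x\}$. So $\mathbb S\cap\mathbb T$ is a connected curve, and it contains $(x,0)$ and $(y,1)$. It has codimension $p$ in $\mathbb S$, whence
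\begin{equation}\label{eq:intersection}
\rhom(\kk_{\mathbb T},\kk_{\mathbb S}[p])\cong\kk_{\mathbb S\cap\mathbb T}.
\end{equation}
In the same way $\Hom(\kk_T,\kk_S[p])\cong\kk$. The generator of this group is the composition $\kk_T\to\delta_x\to\kk_S[p]$ of the restriction with the Gysin morphism.

We now use Theorem~\ref{thm:sheaf}. As $\kk_T$ avoids $U^-$, the morphism $\kk_T\to\delta_x$ lifts to $\mathcal R$. As $\kk_S$ avoids $U^+$, the composition $\mathcal R\to\delta_x\to\kk_S[p]$ extends to $\mathcal N$. The generator therefore factors as
\begin{equation}\label{eq:factor}
\kk_T\longrightarrow\mathcal N\longrightarrow\kk_S[p].
\end{equation}

A conormal $(\eta,\zeta)$ of $\mathbb T$ over $\lambda$ consists of a conormal $\eta$ of $T_\lambda$ and of $\zeta=-\eta(\partial_\lambda\iota_\lambda)\,\mathrm d\lambda$. Since the deformation has compact support, $\kk_{\mathbb T}$ satisfies \eqref{eq:cone} for a compact cone of spacelike covectors. Likewise $\kk_{\mathbb S}$ satisfies \eqref{eq:cone} for a compact cone of timelike covectors. The sheaf $\mathcal N$ avoids both cones. By Lemma~\ref{lem:invariance}, with $Q=\R$ and $Q_0=(-\infty,0)$, there are morphisms
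\[
\kk_{\mathbb T}\longrightarrow q^{-1}\mathcal N\longrightarrow\kk_{\mathbb S}[p]
\]
whose restrictions to $\{\lambda<0\}$ are the pullbacks of those in \eqref{eq:factor}.

By \eqref{eq:intersection}, their composition is a locally constant function on the curve $\mathbb S\cap\mathbb T$. It is nonzero for $\lambda<0$, hence its germ at $(y,1)$ is nonzero. Consequently $\mathcal N$ does not vanish on any neighborhood of $y$, and $y\in\supp\mathcal N\subset\overline{\mathcal E_x}$.
\end{proof}

\begin{rem}\label{rem:analytic}
Let $g$ be real-analytic. The Jacobian of $\exp_x$ is then an analytic function on the open cone of non-null vectors, and it is nonzero near the origin. So the non-conjugate vectors are dense in this cone. If $\mathcal E_x$ is dense, it follows that an \emph{open} dense set of points is joined to $x$ by geodesics along which they are not conjugate to $x$.
\end{rem}

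\begin{cor}\label{cor:product}
Let $M=M_+\times M_-$ be a product of connected complete Riemannian manifolds, and write tangent vectors as $v=(v_+,v_-)$. Let $g$ be a complete semi-Riemannian metric on $M$. Assume that for all compact sets $K_\pm\subset M_\pm$ there is $\varepsilon>0$ such that, for $v\ne0$,
\[
\begin{aligned}
g(v,v)&>0&&\text{at points of }M_+\times K_-,\ \text{ if }|v_-|\le\varepsilon|v_+|,\\
g(v,v)&<0&&\text{at points of }K_+\times M_-,\ \text{ if }|v_+|\le\varepsilon|v_-|.
\end{aligned}
\]
Then $\mathcal E_x$ is dense in $M$ for every $x$.
\end{cor}

\begin{proof}
Given $x=(x_+,x_-)$ and $y=(y_+,y_-)$, take $S=M_+\times\{x_-\}$ and $T=\{x_+\}\times M_-$. Let $c:[0,1]\to M_+$ be a smooth path from $x_+$ to $y_+$, and let $K_+$ be its image. Since $M_-$ is complete, there are compactly supported smooth functions $\beta:M_-\to[0,1]$ with $\beta(y_-)=1$ and with arbitrarily small gradient. If $|\mathrm d\beta|\max|c'|\le\varepsilon$, the embeddings $w\mapsto\big(c(\lambda\beta(w)),w\big)$ of $M_-$ are timelike, and they move $T$ to $y$. The argument for $S$ is the same.
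\end{proof}

For instance, the corollary applies to every complete metric on $\R^n$ whose light cones lie between those of two flat metrics $\mathrm dz_+^2-a\,\mathrm dz_-^2$, $a>0$.

\begin{cor}\label{cor:closed}
Let $M$ be closed, and let $TM=E_+\oplus E_-$ be an orthogonal splitting which is parallel for some Riemannian metric. Let $g$ be a complete semi-Riemannian metric, positive definite on $E_+$ and negative definite on $E_-$. Then the exponential maps of $M$ and of its universal cover have dense image. If $g$ is real-analytic, then, for each $x$ and for a residual set of points $y$, every homotopy class of paths from $x$ to $y$ contains a geodesic.
\end{cor}

\begin{proof}
By de Rham's theorem the universal cover is a Riemannian product. By compactness of $M$, the lift of $g$ satisfies the hypothesis of Corollary~\ref{cor:product}. For the last statement, intersect the deck translates of the open dense set given by Remark~\ref{rem:analytic}.
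\end{proof}

\subsection{Pencils of metrics}
Recall that $\cat(M)$ is the least $m$ such that $M$ is covered by $m+1$ open sets, each contractible in $M$. One has $\cat(M)\le\dim M$. We need a sheaf version of the classical cup-length argument. Let us call a morphism between locally constant sheaves a \emph{ghost} if it induces zero on the cohomology of the stalks. As $M$ is connected, it suffices to check this at one point.

\begin{lem}\label{lem:ghost}
A composition of $\cat(M)+1$ ghosts is zero.
\end{lem}

\begin{proof}
Let $\rho_j:\Lambda_j\to\Lambda_{j+1}$, $0\le j\le m=\cat(M)$, be ghosts. Let $O_0,\dots,O_m$ be open sets that cover $M$ and are contractible in $M$, and set $Z_j=M\setminus O_j$.

Pull $\rho_j$ back by a contraction of $O_j$ and use (F1). We find that $\rho_j|_{O_j}$ is isomorphic to the constant morphism defined by a stalk of $\rho_j$. This is zero, since $\kk$ is a field. Hence $\rho_j$ factors through $\Lambda_j\to(\Lambda_j)_{Z_j}$. These restriction morphisms are natural, so by induction $\rho_j\circ\dots\circ\rho_0$ factors through $(\Lambda_0)_{Z_0\cap\dots\cap Z_j}$. For $j=m$ this sheaf is zero.
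\end{proof}

\begin{teo}\label{thm:pencil}
Let $M$ be closed and let $x\in M$. Let $C$ and $H$ be smooth fiberwise quadratic forms on $T^*M$ which Poisson commute, with $C$ positive definite. For all $a\in\R$, with at most $\cat(M)$ exceptions, there is $\varepsilon>0$ such that $\mathcal E_x$ is dense for every complete semi-Riemannian metric $g$ satisfying
\begin{equation}\label{eq:near}
|g^*-(H+aC)|<\varepsilon\,C\qquad\text{on }\dot T^*M.
\end{equation}
\end{teo}

\begin{proof}
The function $\varrho=-H/C$ on $\dot T^*M$ is invariant under the geodesic flow of $C$, and $H+aC=(a-\varrho)C$. The function $\sqrt{\max(-H-aC,0)}$ is positive exactly on $\{\varrho>a\}$. It is a complete Hamiltonian, since its flow preserves both $H$ and $C$. Let $R_a\to\delta_x$ be the corresponding morphism of Corollary~\ref{cor:dual}, and let $\Lambda_a=L_{\sqrt C}R_a$, a locally constant sheaf. For $a<b$, the universal properties give morphisms
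\[
R_a\to R_b,\qquad\rho_{ab}:\Lambda_a\to\Lambda_b,
\]
and by uniqueness $\rho_{bc}\circ\rho_{ab}=\rho_{ac}$.

We first show that $\rho_{ab}\ne0$. Let $n=\dim M$. The restriction $\kk_M\to\delta_x$ lifts to $R_a$. The composition of $R_b\to\delta_x$ with the Gysin morphism $\delta_x\to\kk_M[n]$ extends to $\Lambda_b$. The resulting morphism
\[
\kk_M\to R_a\to\Lambda_a\xrightarrow{\ \rho_{ab}\ }\Lambda_b\to\kk_M[n]
\]
equals $\kk_M\to\delta_x\to\kk_M[n]$. This is the nonzero class in $H^n(M;\kk)$.

Call $a$ \emph{exceptional} if $\rho_{a-\varepsilon,a+\varepsilon}$ is a ghost for every $\varepsilon>0$. If there were $\cat(M)+1$ exceptional values, some $\rho_{bc}$ would be a composition of $\cat(M)+1$ ghosts. This is impossible by Lemma~\ref{lem:ghost}.

Let $a$ be non-exceptional. Choose $\varepsilon$ such that $\rho_{bc}$ is not a ghost, where $b=a-\varepsilon$ and $c=a+\varepsilon$. Let $g$ be a complete metric satisfying \eqref{eq:near}, and let $\mathcal R$ and $\mathcal N$ be the sheaves of Theorem~\ref{thm:sheaf}. By \eqref{eq:near},
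\[
\{\varrho\le b\}\subset U^+,\qquad\{\varrho\ge c\}\subset U^-.
\]
Thus $R_b$ avoids $U^-$, and $\mathcal R$ avoids $\{\varrho>c\}$. The morphism $R_b\to R_c$ therefore factors as $R_b\to\mathcal R\to R_c$.

Since $\Lambda_c$ is locally constant, the composition $\mathcal R\to R_c\to\Lambda_c$ extends to $\mathcal N$. Since $\mathcal N$ avoids the invariant cone $\{\varrho\le b\}$, the composition $R_b\to\mathcal R\to\mathcal N$ extends to $\Lambda_b$, by Remark~\ref{rem:riem}. The resulting morphism
\[
\Lambda_b\longrightarrow\mathcal N\longrightarrow\Lambda_c
\]
extends $R_b\to R_c\to\Lambda_c$, so it is $\rho_{bc}$. As $\rho_{bc}$ is not a ghost, no stalk of $\mathcal N$ vanishes. Theorem~\ref{thm:sheaf}(c) concludes the proof.
\end{proof}

\section{Some examples and final remarks}\label{sec:final}

\subsection{The role of the hypotheses}
None of the three hypotheses of Theorem~\ref{thm:main} (mobility of $T$, mobility of $S$, completeness) can be omitted.

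\begin{example}
Consider de Sitter space $\{\langle z,z\rangle=1\}\subset\R^{n,1}$, $n\ge2$. The closure of the image of $\exp_x$ is $\{y:\langle x,y\rangle\ge-1\}$; see \cite{Sa}. The level set $S$ of the time coordinate through $x$ is a compact spacelike Cauchy hypersurface, and it can be moved to any point. So the condition on $T$ is needed.

In this example Theorem~\ref{thm:main} is sharp. If $\langle x,y\rangle>1$, take for $T$ the timelike geodesic through $x$ and $y$. If $|\langle x,y\rangle|<1$, the two points lie in a static patch, which is conformal to $\R\times\mathbb H^{n-1}$. The vertical line through $x$ is properly embedded in de Sitter space, and it can be moved to $y$ as in the proof of Corollary~\ref{cor:product}.
\end{example}

\begin{example}
The universal cover of anti-de Sitter space is conformal to the product of a timelike line and an open hemisphere. The hemisphere through $x$ is a properly embedded spacelike hypersurface, and the vertical line through $x$ can be moved to any point. Yet $\exp_x$ misses an open set \cite[\S5.2]{HE}. So the condition on $S$ is needed.
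\end{example}

\begin{example}
The metric $\mathrm dr^2+r^2(\mathrm du^2-\mathrm dt^2)$, $r>0$, is conformal to the Minkowski metric of $\R^3$, with third coordinate $\log r$. It satisfies all hypotheses of Corollary~\ref{cor:product} except completeness. A geodesic projects into a straight line of the $(u,t)$-plane. If this line is spacelike, with arclength $\vartheta$, the geodesic lies in the flat surface $\mathrm dr^2+r^2\mathrm d\vartheta^2$, so $\vartheta$ varies along it by less than $\pi$. Points with $(\Delta u)^2-(\Delta t)^2>\pi^2$ are therefore not joined.
\end{example}

Compactness cannot replace the condition on the cones, as the following variant of an example of Bates \cite{Ba} shows.

\begin{example}
On the torus $(\R/4\pi\Z)^4$, with coordinates $z_1,z_2,w_1,w_2$, let
\[
g=2(\theta_1\,\mathrm dw_1+\theta_2\,\mathrm dw_2),\qquad\theta_1+i\theta_2=e^{-iz_1}(\mathrm dz_1+i\,\mathrm dz_2).
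\]
The fields $\partial_{w_j}$ are Killing, so $c_j=\theta_j(\gamma')$ is constant along a geodesic $\gamma$. The remaining momenta satisfy a linear system with bounded coefficients, and $g$ is complete. But $z_1'=c_1\cos z_1-c_2\sin z_1$, so $z_1$ varies by less than $\pi$ along every geodesic.
\end{example}

\subsection{Invariant metrics on compact Lie groups}
Let $G$ be a compact connected Lie group with a bi-invariant semi-Riemannian metric, as in \cite{JP}. Its Lie algebra is a direct sum $\mathfrak g_+\oplus\mathfrak g_-$ of a positive and a negative ideal. The corresponding distributions are parallel for a bi-invariant Riemannian metric. Corollary~\ref{cor:closed} thus applies to every complete metric on $G$, invariant or not, which is still positive on the first distribution and negative on the second. An arbitrary left-invariant metric need not be of this kind, and we turn to Theorem~\ref{thm:pencil}.

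\begin{cor}\label{cor:groups}
Let $M$ be a homogeneous space of a compact connected Lie group $G$. Among the $G$-invariant semi-Riemannian metrics on $M$ there is an open dense set of full measure whose elements $g$ have the following properties:
\begin{itemize}
\item[(a)] each point of $M$ is joined by geodesics of $g$ to an open dense set of points;
\item[(b)] for every complete metric that is sufficiently $C^0$-close to $g$, the exponential map at each point has dense image.
\end{itemize}
\end{cor}

\begin{proof}
Let $C$ be the dual of a normal homogeneous Riemannian metric. It is a function of the moment map of $G$, so it Poisson commutes with every invariant quadratic form $H$. In particular all invariant metrics are complete, as was proved by Marsden \cite{Ma}.

Property (b) defines an open set of invariant metrics. We apply Theorem~\ref{thm:pencil}, noting that by homogeneity the exceptional values and the number $\varepsilon$ can be chosen independently of $x$. On each line $H+\R C$, property (b) holds for all nondegenerate members with at most $\cat(M)$ exceptions. By Fubini's theorem it holds on a set of full measure. Invariant metrics are real-analytic, so (a) follows from (b) and Remark~\ref{rem:analytic}.
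\end{proof}

Every bi-invariant metric on a compact connected Lie group is geodesically connected, since its exponential map is that of the group. For left-invariant metrics this is false.

\begin{prop}\label{prop:su3}
The group $\mathrm{SU}(3)$ carries a left-invariant metric of signature $(4,4)$ which is not geodesically connected.
\end{prop}

\begin{proof}
Let $k=\operatorname{diag}(1,-1,-1)$. Both eigenspaces of the involution $\mathrm{Ad}_k$ of $\mathfrak{su}(3)$ have dimension $4$. Choose a nondegenerate symmetric form for which both are isotropic, and let $g$ be its left-invariant extension. The right translation $\psi$ by $k$ is an involution without fixed points, and $\psi^*g=-g$. It maps geodesics to geodesics, and it preserves every right-invariant vector field $Y$. These fields are Killing.

Suppose that $\gamma:[0,1]\to\mathrm{SU}(3)$ is a geodesic from the identity to $k$. The geodesics $\gamma_1(t)=\psi(\gamma(t))$ and $\gamma_2(t)=\gamma(1-t)$ both start at $k$. For each $Y$, the conserved quantities $g(\gamma_1',Y)$ and $g(\gamma_2',Y)$ are both equal to $-g(\gamma',Y)$. Since the fields $Y$ span the tangent space at $k$, we get $\gamma_1=\gamma_2$. Then $\gamma(1/2)$ is a fixed point of $\psi$, a contradiction.
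\end{proof}

\subsection{A final remark}
Our conclusions concern the closure of the image of the exponential map, and in this respect they are weaker than the Riemannian theorem. We do not know whether the closure can be removed in Theorem~\ref{thm:main}, nor whether the exponential map of \emph{every} left-invariant metric on a compact Lie group has dense image. It is also natural to expect that, at a generic point $y$, the stalk of $\mathcal N$ is a Morse homology for the geodesics from $x$ to $y$, graded up to sign and shift by the Maslov index computed in \cite{JP} for locally symmetric manifolds. We have neither proved nor used this.

\end{document}
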